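\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\HN}{{\mathcal H}_N}
\newcommand{\F}{{\mathcal F}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Eigenstates of the quantum baker's map]
{On the mass and the zeros of eigenstates of the quantum baker's map}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider individual eigenstates of the Balazs--Voros quantization of
the baker's map. We prove that the mass of an eigenstate in any given
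open set is bounded below, uniformly in Planck's constant. As a
consequence, the zeros of every sequence of eigenstates become
uniformly distributed on the torus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
This paper is about the extent to which an eigenstate of a
\emph{discontinuous} chaotic map can be localized. We begin with the
definitions. Write $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. Fix an integer
$M\geq2$ and let $I_l=[\frac lM,\frac{l+1}M)$ for $0\leq l<M$. The
baker's map of $\T^2=[0,1)^2$ is
$$
T(q,p)=\Big(Mq-l,\frac{p+l}M\Big),\qquad q\in I_l .
$$

Fix $\theta=(\theta_1,\theta_2)\in[0,1)^2$. For $N=MK$, with $K$ a
positive integer, let $\HN$ be the space of functions $\psi:\Z\to\C$
with $\psi(j+N)=e(\theta_2)\psi(j)$, normed by
$\|\psi\|^2=\sum_{j\bmod N}|\psi(j)|^2$. Set $q_j=(j+\theta_1)/N$,
$p_k=(k+\theta_2)/N$ and
$$
\widehat\psi(k)=\frac1{\sqrt N}\sum_{j\bmod N}\psi(j)e(-Nq_jp_k).
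$$
The \emph{quantum baker's map} is the unitary operator $B$ on $\HN$
defined by
\begin{equation}\label{def}
\widehat{B\psi}(lK+k)=\frac1{\sqrt K}\sum_{j=0}^{K-1}\psi(lK+j)\,
e\Big(-\frac{(j+\theta_1)(k+\theta_2)}K\Big)
\end{equation}
for $0\leq l<M$ and $0\leq k<K$. The case $\theta=(0,0)$ is due to
Balazs and Voros \cite{BV}, and $\theta=(\frac12,\frac12)$ to Saraceno
\cite{Sa}. An \emph{eigenstate} is a unit eigenvector of $B$.

The distribution of a unit vector $\psi$ in phase space is described
by its Husimi function
$$
H_\psi(q,p)=\sqrt{2N}\,e^{-2\pi Np^2}|\Theta_\psi(q-ip)|^2,\qquad
\Theta_\psi(z)=\sum_{j\in\Z}\psi(j)e^{-\pi N(z-q_j)^2}.
$$
This is a probability density on $\T^2$. It has exactly $N$ zeros,
counted with their multiplicities as zeros of $\Theta_\psi$. A
\emph{semiclassical measure} is a weak limit of $H_\psi\,dq\,dp$ along
a sequence of eigenstates with $N\to\infty$. We ask whether such a
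measure can vanish on an open set.

\subsection{Example: the Walsh quantization}
For $N$ a power of $M$, one can quantize the same map $T$ with the
Walsh transform in place of the Fourier transform. Anantharaman and
Nonnenmacher \cite{AN} constructed tensor product eigenstates for this
model whose limits are singular measures. For $M=4$, say, the limit can
be carried by a Cantor set. So the classical dynamics alone does not
decide the question.

\subsection{Example: smooth systems}
For quantized hyperbolic automorphisms of $\T^2$, a semiclassical
measure can put half of its mass on a periodic orbit \cite{FND}.
Nevertheless its support is always the whole torus, by a theorem of
Schwartz \cite{Sc}. Full support was first established by Dyatlov and
Jin \cite{DJ} for the Laplacian on compact hyperbolic surfaces, and
was extended to variable negative curvature in \cite{DJN}. These
results rest on the fractal uncertainty principle of Bourgain and
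Dyatlov \cite{BD}, together with an Egorov theorem valid on the whole
phase space.

\subsection{}
For $B$ the Egorov theorem fails at the discontinuities of $T$, where
diffraction takes place. The diffraction is strong enough to produce
anomalies in the traces of powers of $B$ \cite{L}. Quantum ergodicity,
namely equidistribution of \emph{almost all} eigenstates, was proved by
De Bi\`evre and Degli Esposti \cite{DD} for observables depending on
$q$, and by Degli Esposti, Nonnenmacher and Winn \cite{DNW} in general.
Shou \cite{Sh} refined this to shrinking spectral windows. These
results leave room for exceptional sequences, even for one that
concentrates entirely at the origin. We show:

\begin{thm}\label{thm:mass}
For every nonempty open set $U\subset\T^2$ there is a constant
$c=c(U,M,\theta)>0$ such that for all $N$ and all eigenstates
$\psi\in\HN$,
$$
\int_U H_\psi(q,p)\,dq\,dp\geq c .
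$$
In particular, every semiclassical measure has support $\T^2$.
\end{thm}

Leboeuf and Voros \cite{LV} proposed, on numerical evidence, that the
spreading of the zeros of $H_\psi$ over phase space is a signature of
chaos. Nonnenmacher and Voros \cite{NV} proved that the zeros
equidistribute whenever the mass does. By \cite{DNW}, this covers
almost all eigenstates of $B$. Theorem~\ref{thm:mass} removes the
exceptions:

\begin{thm}\label{thm:zeros}
For any sequence of eigenstates $\psi\in\HN$ with $N\to\infty$, the
zeros $z_1,\dots,z_N$ of $H_\psi$ satisfy
$$
\frac1N\sum_{j=1}^NF(z_j)\to\int_{\T^2}F(q,p)\,dq\,dp
\qquad\text{for all }F\in C(\T^2).
$$
\end{thm}

The constant in Theorem~\ref{thm:mass} is not effective. We do not
decide whether Lebesgue measure is the only semiclassical measure.

\subsection{}
The proof of Theorem~\ref{thm:mass} has three steps. Suppose that a
semiclassical measure $\mu$ vanishes on a nonempty open set.

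In Section~\ref{sec:hole} we show that $\mu$ is carried by the cross
$\{q=0\}\cup\{p=0\}$. Here we use the fractal uncertainty principle and
the expansion into words of \cite{DJ}. The removal of the logarithmic
loss in \cite{DJ} needs a long time Egorov theorem, and we replace it
by an application of the three circles theorem.

The other two steps deal with diffraction. In Section~\ref{sec:cross}
we show that $\mu$ must be the point mass at the origin. The main
obstacle is a state of bounded momentum which diffraction keeps on the
line $p=0$. Such a state solves a functional equation, which we rule
out by analytic continuation. In Section~\ref{sec:origin} we exclude
the point mass. Near the origin $B$ is modelled by a singular integral
operator, and although this operator has norm one on $L^2$, its powers
decay on $L^{5/2}$ (Appendix~\ref{app}).

Both theorems are deduced in Section~\ref{sec:zeros}.

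\section{Analysis on $\HN$}

\subsection{Preliminaries}\label{sec:prelim}
Implied constants may depend on $M$ and $\theta$. For a function $f$
on $\T$, let $f(Q)$ be the operator multiplying $\psi(j)$ by $f(q_j)$,
and $f(P)$ the operator multiplying $\widehat\psi(k)$ by $f(p_k)$.
Then $e(nQ)$ shifts $\widehat\psi$ by $n$ places, and $e(nP)$ shifts
$\psi$ by $n$ places. Expanding in Fourier series gives two facts:
\begin{itemize}
\item $\|[f(Q),g(P)]\|\to0$ for continuous $f,g$.
\item If $f^{(k)}\ll_k x^{-k}$ for all $k$, and the sets
$Y,Y'\subset\T$ are at distance at least $y$, where
$Nxy\geq N^\epsilon$, then
\begin{equation}\label{local}
\one_Y(P)f(Q)\one_{Y'}(P)=O(N^{-\infty}).
\end{equation}
The same holds with $Q$ and $P$ exchanged.
\end{itemize}
A Gaussian integral shows that for $a,b\in\Z$,
$$
\int_{\T^2}H_\psi\,e(aq+bp)\,dq\,dp=
e^{-\pi(a^2+b^2)/2N}e\Big(\frac{ab}{2N}\Big)
\langle e(aQ)e(bP)\psi,\psi\rangle .
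$$
Hence along a sequence with semiclassical measure $\mu$, and for
continuous $f,g$,
\begin{equation}\label{measure}
\langle f(Q)g(P)\psi,\psi\rangle\to\int f(q)g(p)\,d\mu .
\end{equation}

Put $\Pi_l=\one_{I_l}(P)$, so that $B\one_{I_l}(Q)=\Pi_lB$. We have
$\widehat\psi(k+N)=e(-\theta_1)\widehat\psi(k)$, and the last block of
\eqref{def} can be rewritten as
\begin{equation}\label{last}
\widehat{B\psi}(k)=\frac1{\sqrt K}\sum_{j=-K}^{-1}\psi(j)\,
e\Big(-\frac{(j+\theta_1)(k+\theta_2)}K\Big),\qquad -K\leq k<0 .
\end{equation}

The antiunitary map $\JJ\psi=\overline{\widehat\psi}$ sends $\HN$ to
the space with parameters $(\theta_2,\theta_1)$ and exchanges $Q$ with
$P$. By \eqref{def}, $\JJ B^{-1}\JJ^{-1}$ is the quantum baker's map on
that space. We refer to this symmetry as \emph{duality}.

The next lemma locates the failure of the Egorov theorem. Let
$\Sigma_D$ be the set of $x\in\T$ with $\dist(x,\frac1M\Z)\leq(D+1)/N$.

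\begin{lem}\label{lem:egorov}
Let $f(x)=\sum f_ne(nx)$. Put $\Lambda=2\sum_n|f_n|$ and
$\Lambda_D=2\sum_{|n|>D}|f_n|$. Then for all $u\in\HN$,
\begin{align}
\|f(Q)Bu-Bf(MQ)u\|&\leq\Lambda\|\one_{\Sigma_D}(P)Bu\|+\Lambda_D\|u\|,
\label{eg1}\\
\|f(MP)Bu-Bf(P)u\|&\leq\Lambda\|\one_{\Sigma_D}(Q)u\|+\Lambda_D\|u\|.
\label{eg2}
\end{align}
\end{lem}

\begin{proof}
The Fourier transform of $e(nQ)Bu$ is $\widehat{Bu}$ shifted by $n$
places. By \eqref{def}, that of $Be(nMQ)u$ is $\widehat{Bu}$ shifted
cyclically by $n$ places within each block $[lK,(l+1)K)$, with a phase
on the entries that wrap around. If $|n|\leq D$, these two unitary
shifts agree on the entries with $p_k\notin\Sigma_D$. Summing over $n$
gives \eqref{eg1}, and \eqref{eg2} follows by duality.
\end{proof}

\subsection{Background on the fractal uncertainty principle}
A closed set $X\subset\R$ is \emph{$\nu$-porous on scales $h$ to $1$}
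if every interval $I$ with $h\leq|I|\leq1$ contains an interval of
length $\nu|I|$ disjoint from $X$. Let $\F_h$ be the operator on
$L^2(\R)$ with kernel $(2\pi h)^{-1/2}e^{-ix\xi/h}$. The theorem of
Bourgain and Dyatlov \cite{BD}, in the form stated in
\cite[\S2.3]{D}, says that for each $\nu>0$ there is $\beta_0>0$ with
\begin{equation}\label{fup}
\|\one_Y\F_h\one_X\|\ll_\nu h^{\beta_0}
\end{equation}
for all $X,Y\subset[0,1]$ which are $\nu$-porous on scales $h$ to $1$.

\begin{lem}\label{lem:fup}
For each $\nu>0$ there are $\rho\in(0,1)$ and $\beta>0$ such that if
$X,Y\subset[0,1]$ are $\nu$-porous on scales $C_0N^{-\rho}$ to $1$,
then
$$
\|\one_X(Q)\one_Y(P)\|\ll_{\nu,C_0}N^{-\beta}.
$$
\end{lem}

\begin{proof}
We must bound the matrix $N^{-1/2}e(-Nq_jp_k)$, where $q_j\in X$ and
$p_k\in Y$. Split the indices $j$ and $k$ into residue classes modulo
$R=\lceil C_0N^{1-\rho}\rceil$, and fix one class of each. Fix
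$0<\eta<\min(\frac1{100},1-\theta_1,1-\theta_2)$. Let $X'$ and $Y'$ be
the unions of the corresponding intervals $[q_j,q_j+\eta/N]$ and
$[p_k,p_k+\eta/N]$.

Put $h=1/(2\pi N)$ and $\nu'=\min(\frac\nu2,\frac17)$. For large $N$,
the sets $X',Y'$ are $\nu'$-porous on scales $h$ to $1$. Indeed, above
the scale $R/N$ this is inherited from $X$ and $Y$, while a shorter
interval meets at most two of the small intervals.

At $x=q_j+s/N$ and $\xi=p_k+t/N$, the function $\sqrt N\,e(-Nq_jp_k)$
is the kernel of $\F_h$ multiplied by $e(sp_k+tq_j+st/N)$. In the power
series of this factor, each term is a function of $x$ times a function
of $\xi$, so the multiplication increases operator norms by at most
$e^{6\pi}$. The resulting kernel is constant on cells, and its norm is
$\eta$ times that of our submatrix. By \eqref{fup}, the full matrix
has norm $\ll R^2N^{-\beta_0(\nu')}$. Now take $\rho$ close to $1$.
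\end{proof}

\subsection{A consequence of the three circles theorem}
The following lemma converts decay of a damped propagator into
information about exact eigenstates. Complex interpolation of a
product of operators is used in a similar spirit in \cite{SBT}.

\begin{lem}\label{lem:circles}
Let $\psi$ be an eigenstate. Let $W(\zeta)$ be a product, in any
order, of one operator $G$ with $\|G\|\leq1$, any number of factors
$B$, and $n$ factors $1-(1-\zeta)C_i$, where $0\leq C_i\leq1$ and
$\|C_i\psi\|\leq\epsilon$. Suppose that $\|W(\zeta)\|\leq r^{\kappa n}$
on $|\zeta|=r$, for some $0<r<1$ and $\kappa>0$. Then
$$
|\langle G\psi,\psi\rangle|\leq e^{-\kappa L}+L\epsilon
\qquad\text{for }0<L\leq n\log(1/r).
$$
\end{lem}

\begin{proof}
Let $F(\zeta)=\langle W(\zeta)\psi,\psi\rangle$. All the factors are
contractions when $|\zeta|\leq1$. So the function
$\log|F(\zeta)|-\kappa n\log|\zeta|$, which is subharmonic on the
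annulus $r<|\zeta|<1$, is nonpositive on its boundary. At
$\zeta=e^{-L/n}$ we get $|F(\zeta)|\leq e^{-\kappa L}$.

Write $W=W_1GW_2$, where $W_1$ and $W_2$ contain $n_1$ and $n_2$ of the
factors depending on $\zeta$. Since $\psi$ is an eigenvector of $B$,
telescoping gives
$$
\|W_2(\zeta)\psi-W_2(1)\psi\|\leq n_2(1-\zeta)\epsilon,
$$
and likewise for $W_1^*$. Hence $|F(\zeta)-F(1)|\leq L\epsilon$.
Finally, $|F(1)|=|\langle G\psi,\psi\rangle|$.
\end{proof}

In Sections~\ref{sec:hole}--\ref{sec:origin}, $\psi$ denotes a sequence
of eigenstates with semiclassical measure $\mu$, and limits are taken
along this sequence.

\section{A hole in the support pushes the mass to the cross}
\label{sec:hole}

\begin{prop}\label{prop:hole}
If $\mu$ vanishes on a nonempty open set $U$, then $\mu$ is carried by
$\{q=0\}\cup\{p=0\}$.
\end{prop}

\subsection{Long words}
Choose $a,b\in C_c^\infty(0,1)$ with values in $[0,1]$, each equal to
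$1$ on some interval, and with $\supp a\times\supp b\subset U$. Set
$$
A_1=a(Q)b(P)a(Q),\qquad A_0=1-A_1 .
$$
Then $0\leq A_1\leq1$, and $\|A_1\psi\|\to0$ by \eqref{measure}.

We call a quantity \emph{negligible} if it is $O(N^{-\infty})$,
uniformly in the words, intervals and times appearing below. A vector
$u$ with $\|u\|\leq1$ \emph{lives in} a rectangle $I\times J$ if both
$u-\one_I(Q)u$ and $u-\one_J(P)u$ are negligible.

Each of $A_0,A_1$ has a hole. That is, there are $d\geq1$ and closed
$M$-adic squares $S_0,S_1$ of side $M^{-d}$ such that $A_iu$ is
negligible whenever $u$ lives in $S_i$. It suffices to take $S_0$
where $a(q)=b(p)=1$, and $S_1$ where $a(q)=0$. The only properties of
the contractions $A_i$ used in the next lemma are the existence of
these holes and the bound \eqref{local}, in both variables. Duality
preserves both.

\begin{lem}\label{lem:words}
There are $\nu,C_0>0$, depending only on $M$ and $d$, with the
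following property. Fix $0<\rho<1$ and $g\in C_c^\infty(0,1)$ with
$0\leq g\leq1$, and let $m=\lfloor\rho\log N/\log M\rfloor$. For each
$v\in\{0,1\}^m$ there is a set $X_v\subset[0,1]$, $\nu$-porous on
scales $C_0N^{-\rho}$ to $1$, such that
$W_v=BA_{v_{m-1}}\cdots BA_{v_0}$ satisfies
$$
W_v\,g(P)=W_v\,g(P)\one_{X_v}(Q)+O(N^{-\infty}).
$$
\end{lem}

\begin{proof}
For $d\leq t<m$, call an $M$-adic interval $I$ of length $M^{-t-d}$
\emph{dark at time $t$} if $T^t(I\times[0,1))\subset S_{v_t}$. This is
ensured by prescribing the last $2d$ digits of $I$. Let $X_v$ be
$[0,1]$ with the open middle thirds of all dark intervals removed.
Every $M$-adic interval of length $M^{-s}$, with $0\leq s<m-d$,
contains a dark interval of length $M^{-s-2d}$. This gives the
porosity.

There are $O(N^2)$ dark intervals. So it is enough to show that $W_vu$
is negligible for $u=g(P)\phi$, where $\phi$ is a unit vector supported
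in the middle third of an interval $I$ which is dark at time $t$. We
follow $u$ along the orbit of a rectangle that never meets a
discontinuity. (Compare \cite{DJ0}, where the discontinuities are
removed by a cutoff built into the map.)

Choose $\delta>0$ with $\supp g\subset[\delta,1-\delta]$. For
$0\leq s\leq t$, let $I^{(s)}$ be the interval concentric with $I$ of
length $(\frac12+\frac s{4m})|I|$, and let
$J^{(s)}=[\delta_s,1-\delta_s]$ with $\delta_s=\delta(1-\frac s{2m})$.
As $T^s$ is affine on $I\times[0,1)$, the set
$$
R_s=T^s(I^{(s)}\times J^{(s)})
$$
is a rectangle. By \eqref{local}, $u$ lives in $R_0$. Also
$R_t\subset S_{v_t}$.

For $s<t$, write $T^{-1}R_{s+1}=I^*\times J^*$. Then $I^*$ lies in a
single $I_l$, and $J^*$ is at distance at least $\delta M^{-s}/2$ from
$\Z$. This rectangle contains $R_s$, with horizontal and vertical
margins
$$
x=\frac{M^{s-t-d}}{8m},\qquad y=\frac{\delta M^{-s}}{2m},
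\qquad\text{so that}\quad Nxy\gg\frac{N^{1-\rho}}{m^2}.
$$
Let $Z_s=f_s(Q)\one_{J_s}(P)$. Here $J_s$ is the vertical side of
$R_s$, and $0\leq f_s\leq1$ equals $1$ on the horizontal side, is
supported within $x/3$ of it, and satisfies $f_s^{(k)}\ll_kx^{-k}$.

We claim that $BA_iZ_s\phi'$ lives in $R_{s+1}$ whenever
$\|\phi'\|\leq1$. By \eqref{local}, $w=A_iZ_s\phi'$ lives in the
rectangle $I'\times J'$ obtained by adding margins $x/2$ and $y/2$ to
$R_s$.

First apply \eqref{eg2} to $w$, with $D=\lfloor Nx/4\rfloor$ and with
$f$ equal to $1$ on $J'$, supported in $J^*$, and satisfying
$f^{(k)}\ll_ky^{-k}$. Both error terms are negligible. Thus, up to
negligible errors, $Bw=f(MP)Bw$ and $Bw=\Pi_lBw$. So the momentum of
$Bw$ lies in $(l+J^*)/M$, which is the vertical side of $R_{s+1}$.

This side is at distance at least $y/M$ from $\frac1M\Z$. We may
therefore apply \eqref{eg1} with $D=\lfloor Ny/2M\rfloor$, and with $f$
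equal to $1$ on $MI'-l$, supported in $MI^*-l$, and satisfying
$f^{(k)}\ll_kx^{-k}$. Again both error terms are negligible, so the
position of $Bw$ lies in $MI^*-l$. This proves the claim.

By the claim, we can insert $Z_0,\dots,Z_{t-1}$ successively into the
product $BA_{v_{t-1}}\cdots BA_{v_0}u$. All the factors are
contractions, so the $t$ negligible errors just add up. Hence this
vector lives in $R_t\subset S_{v_t}$, and the next factor $A_{v_t}$
makes it negligible.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hole}}
Take $\nu$ from Lemma~\ref{lem:words}, and then $\rho$ and $\beta$ from
Lemma~\ref{lem:fup}. With $g$ and $m$ as above, consider
$$
W(\zeta)=\big(B(A_0+\zeta A_1)\big)^m\,g(P)g(Q)\,
\big((A_0+\zeta A_1)B\big)^m .
$$
Expand both powers into words. The adjoint of a word $W'$ from the
right-hand power has the form $B^{-1}A_{w_{m-1}}\cdots B^{-1}A_{w_0}$.
By the dual of Lemma~\ref{lem:words}, there is a porous set $Y_w$ with
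$$
g(Q)W'=\one_{Y_w}(P)g(Q)W'+O(N^{-\infty}).
$$
Therefore
$$
\|W_v\,g(P)g(Q)W'\|\leq\|\one_{X_v}(Q)\one_{Y_w}(P)\|+O(N^{-\infty})
\ll N^{-\beta}.
$$
Summing over words gives $\|W(\zeta)\|\ll(1+|\zeta|)^{2m}N^{-\beta}$.
Since $m\asymp\log N$, there are $r\in(0,1)$ and $\kappa>0$ such that
$\|W(\zeta)\|\leq r^{2\kappa m}$ on $|\zeta|=r$ for all large $N$.

Apply Lemma~\ref{lem:circles} with $\epsilon=\|A_1\psi\|$. Letting
$N\to\infty$ and then $L\to\infty$, we obtain $\int g(q)g(p)\,d\mu=0$.
As $g$ was arbitrary, $\mu$ vanishes on the open square $(0,1)^2$.
\qed

\section{Mass on the cross lies at the origin}\label{sec:cross}

\begin{prop}\label{prop:cross}
If $\mu$ is carried by $\{q=0\}\cup\{p=0\}$, then $\mu$ is the point
mass at the origin.
\end{prop}

By \eqref{measure}, the hypothesis gives
\begin{equation}\label{cross}
\one_Y(P)f(Q)\psi\to0
\end{equation}
for every $f\in C_c(0,1)$ and every closed $Y\subset\T$ not containing
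$0$.

\subsection{A functional equation}
Any $\alpha\in L^2(0,1)$ has an orthogonal expansion
$\alpha(x)=\sum_{k\in\Z}\alpha_k\,e((k+\theta_2)x)$. Let $\alpha_+$ and
$\alpha_-$ be the parts with $k\geq0$ and $k<0$. The two series define
$\alpha_\pm$ on all of $\R$, as boundary values of holomorphic
functions in the upper and lower half-planes respectively.

\begin{lem}\label{lem:fe}
Suppose that $|c|=\sqrt M$ and that for almost all $x\in(0,1)$,
\begin{equation}\label{fe}
\alpha\Big(\frac{x+l}M\Big)=
\begin{cases}
c\,\alpha_+(x),&l=0,\\
0,&0<l<M-1,\\
c\,\alpha_-(x),&l=M-1.
\end{cases}
\end{equation}
Then $\alpha=0$.
\end{lem}

\begin{proof}
We first show that $\alpha_+$ is real analytic on $(0,1)$. Iterating
the equation with $l=0$ gives, for $0<x<1$,
$$
\alpha_+(x)=S_n(x)+c^{-n}\alpha_+(x/M^n),\qquad
S_n(z)=\sum_{s=1}^nc^{-s}\alpha_-(z/M^s).
$$
Let $J\subset(0,1)$ be a compact interval. The intervals $J/M^n$ have
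bounded overlap, so
$$
\sum_n\|\alpha_+-S_n\|^2_{L^2(J)}=\sum_n\int_{J/M^n}|\alpha_+|^2<\infty .
$$
We may thus choose $n_j\in[2^j,2^{j+1})$ with
$\|\alpha_+-S_{n_j}\|_{L^2(J)}\ll2^{-j/2}$.

Let $H^2$ be the Hardy space of the lower half-plane. Since
$|\alpha_-|$ has period $1$, the function $c^{-s}\alpha_-(z/M^s)/(z-i)$
belongs to $H^2$, with squared norm
$$
\int_\R\frac{|\alpha_-(t)|^2}{1+M^{2s}t^2}\,dt\ll1 .
$$
Hence $D_j=(S_{n_{j+1}}-S_{n_j})/(z-i)$ satisfies
$$
\|D_j\|_{H^2}\ll2^j,\qquad\|D_j\|_{L^2(J)}\ll2^{-j/2}.
$$
Let $\Phi$ be the outer function in the lower half-plane whose boundary
modulus is $1$ on $J$ and $2^{-3/2}$ elsewhere. Then
$\|D_j\Phi^j\|_{H^2}\ll2^{-j/2}$.

If $J_0$ is a compact interval in the interior of $J$, there is $y_0>0$
such that $|\Phi(x-iy)|\geq2^{-1/4}$ for $x\in J_0$ and
$0\leq y\leq y_0$. It follows that
$$
\|D_j(\cdot-iy)\|_{L^2(J_0)}\ll2^{-j/4},\qquad0\leq y\leq y_0 .
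$$
So $S_{n_j}$ converges in this rectangle to a holomorphic function,
whose $L^2$ boundary value on $J_0$ is $\alpha_+$. As $\alpha_+$ is also
a boundary value from above, Morera's theorem shows that it is
holomorphic across the interior of $J_0$.

The same argument applies to $\alpha_-$, using the equation with
$l=M-1$, dilations centred at $1$, and the upper half-plane. Thus
$\alpha$ is real analytic on $(0,1)$. If $M\geq3$ it vanishes on an
interval, and we are done.

Let $M=2$. The function $c\alpha_+(2z)$ is holomorphic in the upper
half-plane, and agrees with the analytic continuation of $\alpha$ just
above $(0,\frac12)$. So it does so just above all of $(0,1)$. Taking
boundary values on $(\frac12,1)$ and comparing with \eqref{fe}, we find
that $\alpha_+(2x)=\alpha_-(2x-1)$ there. In other words,
$e(\theta_2)\alpha_+=\alpha_-$ on $(0,1)$. These two functions are
orthogonal, so both vanish.
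\end{proof}

\subsection{Momenta at bounded distance from a discontinuity}

\begin{lem}\label{lem:low}
Under the hypothesis of Proposition~\ref{prop:cross},
$\widehat\psi(lK+k)\to0$ for all fixed $l,k\in\Z$.
\end{lem}

\begin{proof}
First let $0<l<M$, and write $\psi=f(Q)\psi+(1-f(Q))\psi$ with
$f\in C_c(0,1)$. The first term contributes $o(1)$ to
$\widehat\psi(lK+k)$, by \eqref{cross}. The second contributes at most
$\|1-f\|_{L^2}+o(1)$, by the Cauchy--Schwarz inequality. This can be
made arbitrarily small.

It remains to treat $l=0$. Pass to any subsequence along which the
eigenvalues $\lambda_N$ converge to some $\lambda$, and the step
functions $\sqrt N\psi(\lfloor Nx\rfloor)$ converge weakly in
$L^2(0,1)$ to some $\alpha$. Then $\widehat\psi(k)\to\alpha_k$.

Let $c_l(k)$ be the right side of \eqref{def}, now for any $k\in\Z$.
For fixed $k$, it converges to the $k$-th coefficient of
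$M^{-1/2}\alpha((x+l)/M)$. On the other hand
$c_l(k+K)=e(-\theta_1)c_l(k)$, so for large $N$ the eigenvalue equation
reads
$$
c_l(k)=
\begin{cases}
\lambda_N\,\widehat\psi(lK+k),&k\geq0,\\
\lambda_N\,e(\theta_1)\,\widehat\psi((l+1)K+k),&k<0.
\end{cases}
$$
The limit is $\lambda\alpha_k$ if $l=0$ and $k\geq0$, or if $l=M-1$ and
$k<0$. In all other cases it is zero, by the first paragraph. So
$\alpha$ satisfies \eqref{fe} with $c=\lambda\sqrt M$, and $\alpha=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cross}}
Write $u\approx u'$ if $\|u-u'\|\to0$. Lemma~\ref{lem:low} says that
$\one_{\Sigma_D}(P)\psi\approx0$ for each fixed $D$. For smooth $f$,
the bound \eqref{eg1} and the Fourier series of $f$ then give
\begin{equation}\label{comm}
f(Q)\psi\approx\bar\lambda_NBf(MQ)\psi,\qquad
f(Q)\Pi_l\psi\approx\Pi_lf(Q)\psi .
\end{equation}

Let $f\in C_c^\infty(0,1)$. We show that $f(Q)\Pi_l\psi\approx0$ for
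every $l$. For $0<l<M-1$ this follows from \eqref{cross} and
\eqref{comm}.

For $l=0$, define $f_n(x)=f(M^nx)$ on $[0,M^{-n})$ and $f_n=0$ on the
rest of $[0,1)$. Put $E=\one_{[0,1/4M]}(P)$. By \eqref{cross} and
\eqref{comm},
\begin{equation}\label{back}
f(Q)\Pi_0\psi\approx Ef(Q)\psi
\approx\bar\lambda_NEBf_1(Q)(\Pi_0+\Pi_{M-1})\psi .
\end{equation}
In the momentum basis, the entries of $EBf_1(Q)\Pi_{M-1}$ are
$$
\frac1{\sqrt{KN}}\sum_{j=0}^{K-1}f_1(q_j)e(\omega q_j),\qquad
\omega=k'+\theta_2-M(k+\theta_2),
$$
where $0\leq k+\theta_2\leq K/4$ and $-K\leq k'<0$. Here
$-3N/4\leq\omega\leq0$, so two summations by parts bound the entry by
$O((k+|k'|)^{-2})$. The columns with $k'\leq-D$ therefore have
Hilbert--Schmidt norm $O(1/D)$. The remaining columns act on entries of
$\widehat\psi$ that tend to zero, by Lemma~\ref{lem:low}. So
$\Pi_{M-1}$ may be dropped from \eqref{back}, and
$$
\|f(Q)\Pi_0\psi\|\leq\|f_1(Q)\Pi_0\psi\|+o(1).
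$$
By iteration, the same holds with any fixed $f_n$ in place of $f_1$.
But $\sum_n|f_n|^2$ is a bounded function, so
$\sum_n\|f_n(Q)\Pi_0\psi\|^2\ll1$. Hence $f(Q)\Pi_0\psi\approx0$.

The case $l=M-1$ is the mirror image of this one, with \eqref{last} in
place of the first block of \eqref{def}. Summing over $l$ gives
$f(Q)\psi\approx0$, so $\mu$ is carried by $\{q=0\}$. By duality it is
also carried by $\{p=0\}$. \qed

\section{The origin cannot carry all of the mass}\label{sec:origin}

\begin{prop}\label{prop:origin}
The point mass at the origin is not a semiclassical measure.
\end{prop}

\subsection{Bounds on $\ell^s$}\label{sec:ls}
Let $\|\cdot\|_s$ denote the operator norm on $L^s(\R)$, or on $\HN$
with the norm $(\sum_{j\bmod N}|\phi(j)|^s)^{1/s}$. We use the standard
consequence of M.~Riesz's theorem that for $1<s<\infty$, a Fourier
multiplier $g$ on $\R$ or on $\Z/N\Z$ has norm
\begin{equation}\label{riesz}
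\ll_s\ \sup|g|+\operatorname{Var}(g),
\end{equation}
uniformly in $N$. This applies to $g(P)$, which is conjugate to such a
multiplier by a unimodular function.

It also gives $\|B\|_s\ll_s1$. Indeed, by \eqref{def}, the operator
$B\one_{I_l}(Q)$ moves the value at $lK+j$ to the site $Mj$, then
applies $g(P)$ with
$$
g(x)=\sqrt M\,e(-(M-1)\theta_1x)\one_{I_0}(x),
$$
and finally multiplies by a unimodular function.

\subsection{The local model}
On $L^2(\R)$, let $\F u(\xi)=\int u(x)e(-x\xi)\,dx$. Let $\one_\pm$ be
multiplication by the indicator of $\pm x>0$, and let
$\Pi^\pm=\F^{-1}\one_\pm\F$. Define
\begin{equation}\label{model}
\MM=(\Pi^+\one_++\Pi^-\one_-)\DD,\qquad\DD u(x)=M^{-1/2}u(x/M).
\end{equation}
We embed $\HN$ in $L^2(\R)$ by
$$
\iota\phi=\sum_{-N/2\leq j<N/2}\phi(j)\one_{[j,j+1)} .
$$
For every $s$, the map $\iota$ is an isometry and $\iota^*$ is a
contraction. Also $\iota^*\iota=1$. In this section, $E$ is the
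projection onto the momenta with $-K/2\leq k<K/2$.

Call a bounded sequence $\phi\in\HN$ \emph{central} if
$\one_Y(Q)\phi\approx0$ and $\one_Y(P)\phi\approx0$ for every closed
$Y\subset\T$ not containing $0$. Call a bounded sequence
$u=u_N\in L^2(\R)$ \emph{central} if for every $\eta>0$,
$$
\int_{|x|>\eta N}|u|^2\to0\qquad\text{and}\qquad
\int_{|\xi|>\eta}|\F u|^2\to0 .
$$

\begin{lem}\label{lem:model}
If $\phi$ is central, then so is $EB\phi$, and
$\iota EB\phi\approx\MM\iota\phi$.
\end{lem}

\begin{proof}
We begin with three observations.

(a) \emph{The operators $\one_\pm$, $\Pi^\pm$ and $\DD$ preserve central
sequences.} For $\DD$ this is clear. The condition on $\F u$ is
equivalent to
\begin{equation}\label{transl}
\sup_{|t|\leq1}\|u(\cdot+t)-u\|\to0,
\end{equation}
and it implies $\int_{-1}^1|u|^2\to0$. So it survives multiplication by
$\one_\pm$. The rescaled transform $u\mapsto N^{-1/2}\F u(\cdot/N)$
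exchanges the two conditions in the definition, which gives the claim
for $\Pi^\pm$.

(b) \emph{A sequence $\phi$ is central if and only if $\iota\phi$ is.}
The conditions on the position are the same. Given these,
\eqref{transl} for $\iota\phi$ is equivalent to $e(P)\phi\approx\phi$,
which is the condition on the momentum of $\phi$.

(c) Let $L=K$ or $L=N$. Suppose that $u=\sum\gamma_j\one_{[j,j+1)}$ is
central, where $j$ runs over $L$ consecutive integers, and put
$\Gamma(\xi)=\sum\gamma_je(-(j+\theta_1)\xi)$. Let $\Omega$ be the set
where $-L/2\leq\lfloor L\xi\rfloor<L/2$. \emph{Then, in $L^2(\R)$,}
$$
\F u(\xi)\approx\one_\Omega(\xi)\,
\Gamma\Big(\frac{\lfloor L\xi\rfloor+\theta_2}L\Big).
$$
Indeed, $\F u=\sigma\Gamma$ for a fixed continuous function $\sigma$,
which equals $1$ at $0$ and has no zero in $(-1,1)$. Since $\F u$
concentrates at $0$, we get $\F u\approx\one_\Omega\Gamma$. By
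Parseval's identity modulo $L$, the squared distance from
$\one_\Omega\Gamma$ to the step function above is
$$
\int_0^1\sum_j|\gamma_j|^2\,
\Big|e\Big(\frac{(j+\theta_1)(t-\theta_2)}L\Big)-1\Big|^2dt .
$$
This tends to zero by the condition on the position.

Now let $\phi$ be central. By (a) and (b), so are $\one_\pm\iota\phi$.
Up to $o(1)$, these are the restrictions of $\iota\phi$ to $[0,K)$ and
$[-K,0)$. Apply (c) to these restrictions with $L=K$. Using
$\F\DD u(\xi)=\sqrt M\,\F u(M\xi)$ together with \eqref{def} and
\eqref{last}, we obtain
\begin{equation}\label{step}
\F\MM\iota\phi(\xi)\approx
\sqrt N\,\widehat{B\phi}(\lfloor N\xi\rfloor)\,
\one_{\{-K/2\leq\lfloor N\xi\rfloor<K/2\}} .
\end{equation}
The sequence $\MM\iota\phi$ is central by (a), and hence so is its
rescaled Fourier transform. By \eqref{step}, the complex conjugate of
that transform is $\approx\iota\JJ EB\phi$. So $\JJ EB\phi$ is central
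by (b), and therefore $EB\phi$ is central. Finally, (c) with $L=N$
shows that the right side of \eqref{step} is $\approx\F\iota EB\phi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:origin}}
Suppose that $\mu$ is the point mass at the origin. Let
$\chi_\delta(x)=\max(0,1-\dist(x,\Z)/\delta)$ and
$$
V_\delta=\chi_\delta(Q)\chi_\delta(P)\chi_\delta(Q).
$$
Then $0\leq V_\delta\leq1$. For fixed $\delta$ we have
$V_\delta\psi\approx\psi$, and also $E\psi\approx\psi$. By
\eqref{riesz}, $\|V_\delta\|_s\ll_s1$ uniformly in $\delta$ and $N$. So
by Proposition~\ref{prop:model} below, we can fix $n$ with
$$
\|\iota^*\MM^n\iota V_\delta\|_{5/2}\leq\tfrac18
\qquad\text{for all }\delta\text{ and }N.
$$

Consider the difference
$\mathcal E=\big((EB)^n-\iota^*\MM^n\iota\big)V_\delta$. We claim that
$$
\lim_{\delta\to0}\ \limsup_{N\to\infty}\|\mathcal E\|_2=0 .
$$
Otherwise there are $\delta_i\to0$, integers $N_i$ growing as fast as
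we please, and unit vectors $\phi_i$ with $\|\mathcal E\phi_i\|\gg1$.
If $N_i$ grows fast enough, then $V_{\delta_i}\phi_i$ is central. This
contradicts Lemma~\ref{lem:model}, applied $n$ times.

Since $\|\mathcal E\|_4\ll_n1$, the Riesz--Thorin theorem gives the
same limit for $\|\mathcal E\|_{5/2}$. We can therefore fix $\delta$
so that for all large $N$,
$$
\|(EB)^nV_\delta\|_{5/2}\leq\tfrac14 .
$$
This operator is the value at $\zeta=0$ of
$$
S(\zeta)=\Big(\big(E+\zeta(1-E)\big)B\Big)^n
\big(V_\delta+\zeta(1-V_\delta)\big).
$$
By \S\ref{sec:ls}, the coefficients of this polynomial are bounded on
$\ell^{5/2}$, uniformly in $N$. So there is $r\in(0,1)$, independent of
$N$, with $\|S(\zeta)\|_{5/2}\leq\frac12$ on $|\zeta|=r$. Take
$m=\lceil\log_2N\rceil$. Comparing the $\ell^2$ and $\ell^{5/2}$ norms
gives
$$
\|S(\zeta)^m\|_2\leq N^{1/10}2^{-m}\leq2^{-m/2},\qquad|\zeta|=r .
$$
Thus Lemma~\ref{lem:circles} applies to $W(\zeta)=S(\zeta)^m$, with
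$G=1$, with each $C_i$ equal to $1-E$ or $1-V_\delta$, and with some
$\kappa>0$ independent of $N$. For $L=1$ it yields
$1\leq e^{-\kappa}+o(1)$, a contradiction. \qed

\section{Proofs of the theorems}\label{sec:zeros}

\subsection{Proof of Theorem~\ref{thm:mass}}
For fixed $N$, the integral $\int_UH_\psi$ is continuous and positive
on the unit sphere of $\HN$, so it is bounded below there. If the
theorem fails, there is therefore a sequence of eigenstates with
$N\to\infty$ and $\int_UH_\psi\to0$. A subsequence has a semiclassical
measure $\mu$, and $\mu(U)=0$. By Propositions~\ref{prop:hole} and
\ref{prop:cross}, $\mu$ is the point mass at the origin. This
contradicts Proposition~\ref{prop:origin}. \qed

\subsection{Proof of Theorem~\ref{thm:zeros}}
We use the potential theoretic argument of Nonnenmacher and Voros
\cite{NV} and Shiffman and Zelditch \cite{SZ}, as presented by Rudnick
\cite[\S3]{R}. It requires only a lower bound for the mass in each
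disc.

Put $v_N=\frac1N\log H_\psi$. As distributions on $\T^2$,
\begin{equation}\label{PL}
\frac1{4\pi}\Delta v_N=\frac1N\sum_{j=1}^N\delta_{z_j}-1 .
\end{equation}
The functions $v_N+2\pi p^2$ are subharmonic on $\R^2$. The trivial
bound $H_\psi\ll N^{3/2}$ gives $v_N\leq o(1)$ uniformly. In the other
direction, Theorem~\ref{thm:mass} gives
\begin{equation}\label{disc}
\liminf_{N\to\infty}\ \sup_Uv_N\geq0\qquad\text{for every disc }U.
\end{equation}
By the compactness theorem for subharmonic functions
\cite[Theorem~4.1.9]{H}, every subsequence has a further subsequence
converging in $L^1_{\mathrm{loc}}$ to a function $v\leq0$, with
$v+2\pi p^2$ subharmonic. Moreover, along it
$\limsup\sup_Yv_N\leq\sup_Yv$ for all compact $Y$.

If $v$ were negative at some point, then by upper semicontinuity its
supremum over a small closed disc would be negative. This contradicts
\eqref{disc}. Hence $v_N\to0$ in $L^1(\T^2)$, and the theorem follows
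from \eqref{PL}. \qed

\appendix

\section{An $L^s$-bound for the local model}\label{app}

We estimate the powers of the operator \eqref{model} by diagonalizing
it with the Mellin transform, as in the theory of singular integral
operators with discontinuous coefficients \cite{GK}. As $s$ increases
from $2$, the dilation gains to first order in $s-2$, whereas the
diffraction loses only to second order.

\begin{prop}\label{prop:model}
For $1<s<\infty$ and $n\geq1$,
$$
\|\MM^n\|_s\ll_s n\Big(\frac{M^{1/s-1/2}}{\sin(\pi/s)}\Big)^n .
$$
In particular, $\|\MM^n\|_{5/2}\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Write $\MM=\mathcal R\DD$. The two factors commute, and
$\|\DD\|_s=M^{1/s-1/2}$. We have $\mathcal R=\frac12(1+\mathcal K)$,
where
$$
\mathcal Ku(x)=(\Pi^+-\Pi^-)(\one_+-\one_-)u(x)
=\frac i\pi\,\mathrm{p.v.}\!\int_\R
\frac{\operatorname{sgn}(y)\,u(y)}{x-y}\,dy .
$$
This operator preserves parity. For $x>0$,
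$$
\mathcal Ku(x)=\frac i\pi\,\mathrm{p.v.}\!\int_0^\infty
\Big(\frac1{x-y}\pm\frac1{x+y}\Big)u(y)\,dy,
$$
with the upper sign for odd $u$ and the lower sign for even $u$. For
$0<\operatorname{Re}w<1$ we have
$$
\mathrm{p.v.}\!\int_0^\infty\frac{y^{-w}}{1-y}\,dy=-\pi\cot\pi w,
\qquad
\int_0^\infty\frac{y^{-w}}{1+y}\,dy=\frac\pi{\sin\pi w}.
$$
So on each parity class, $\mathcal R$ is a multiplicative convolution
which multiplies $x^{-w}$ by
$$
\frac12\Big(1-i\cot\pi w\pm\frac i{\sin\pi w}\Big)
=\frac1{1\pm e^{-i\pi w}} .
$$
The map $u\mapsto e^{t/s}u(e^t)$ is an isometry from $L^s(0,\infty)$
onto $L^s(\R)$. It turns $\mathcal R$ into the Fourier multiplier
obtained by setting $w=1/s+i\tau$, namely
$$
m_\pm(\tau)=\frac1{1\pm e^{\pi\tau}e^{-i\pi/s}},\qquad\tau\in\R .
$$
The line through $0$ and $e^{-i\pi/s}$ is at distance $\sin(\pi/s)$
from $-1$. Hence $|m_\pm|\leq1/\sin(\pi/s)$, and $m_\pm'$ is
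integrable. The supremum and the variation of $m_\pm^n$ are therefore
$\ll_sn\sin(\pi/s)^{-n}$, and \eqref{riesz} gives the stated bound.

For $s=5/2$ we have
$$
M^{-1/10}\leq2^{-1/10}<0.94<\sin(2\pi/5),
$$
which proves the last assertion.
\end{proof}

\end{document}
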